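\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{Corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{warning}{Warning}
\numberwithin{equation}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathscr{X}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\sHom}{\mathscr{H}\!om}
\newcommand{\sEnd}{\mathscr{E}\!nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}

\title{Higher rank Brill--Noether theory for all trigonal curves}
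\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The higher rank Brill--Noether problem asks when a curve of genus $g$ carries stable bundles of rank $r$ and degree $d$ with $k$ independent sections, and for the dimension of the family they form. We answer both questions, for all $d$ and $k$, on \textit{every} trigonal curve of genus $g \geq 3\lfloor r^2/4 \rfloor + 2$. In rank two this means $g \geq 5$. The answers do not depend on the curve. They come from a refined stratification of the moduli space, built from the root system $G_2$. We show that the strata are irreducible, compute their dimensions, and decide in terms of the Maroni invariant which are non-empty.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g \geq 2$ over an algebraically closed field of characteristic zero. Higher rank Brill--Noether theory studies the loci
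\[B(r,d,k) := \{E \text{ stable of rank $r$ and degree $d$} : h^0(C,E) \geq k\}.\]
The first two questions are when $B(r,d,k)$ is non-empty and what its dimension is.

For line bundles, the answers are known on general curves and on general curves of given gonality \cite{Pf, JR}. In the second case, the geometry is explained by the splitting type of the push forward to $\pp^1$ \cite{CPJ, L1, LLV}. H.~Larson \cite{L2} described the resulting splitting loci on every trigonal curve. For later work on line bundles on other special curves, see \cite{LV, Lin}.

Much less is known when $r \geq 2$; see the survey \cite{N}. There are existence theorems on general curves \cite{Te}, a solution for slopes less than $2$ \cite{BGN, Me}, and an almost complete answer to the non-emptiness question on hyperelliptic curves \cite{BMNO}. On trigonal curves, Lange and Newstead classified the bundles that compute the Clifford index \cite{LN1} and found bounds and examples in genus $4$, $5$ and $6$ \cite{LN2}. Choi, Flamini and Kim treated rank two bundles of small speciality on general curves of given gonality \cite{CFK}.

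In this paper, we answer both questions on every trigonal curve whose genus is large enough compared with the rank. Let $f: C \to \pp^1$ have degree $3$ and let $H = f^*\O_{\pp^1}(1)$. The \textit{Maroni invariant} is the integer $n \geq 0$ defined by
\[f_*\O_C \cong \O_{\pp^1} \oplus \O_{\pp^1}(-e_1) \oplus \O_{\pp^1}(-e_2), \qquad e_1 = \tfrac{g-n}{2}+1, \quad e_2 = \tfrac{g+n}{2}+1.\]
Given a vector bundle $E$ on $C$, let $F \subset f_*E$ be the sum of the summands of non-negative degree, so that $h^0(C,E) = \chi(F)$. At the generic point, $E$ is a vector space over the function field of $C$, and $F$ is a subspace over the function field of $\pp^1$. Because the field extension is cubic, such subspaces are classified by the root system $G_2$. As a result, $E$ has a canonical filtration
\[0 = E^0 \subset E^1 \subset \cdots \subset E^5 = E\]
with the following property. If $E_i = E^i/E^{i-1}$ has rank $r_i$, then the subsheaf $F_i \subset f_*E_i$ induced by $F$ has rank $a_i$, where
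\[(a_1, \ldots, a_5) = (3r_1,\ 2r_2,\ \tfrac32 r_3,\ r_4,\ 0).\]
We call $\gamma = (r_i, d_i, k_i)_{1 \leq i \leq 5}$, with $d_i = \deg E_i$ and $k_i = \chi(F_i)$, the \textit{type} of $E$. Our strata are
\[\Sigma_\gamma(C,f) := \{E \text{ stable of type } \gamma\}.\]
Thus $B(r,d,k)$ is the union of the strata of rank $r$ and degree $d$ with $k(\gamma) := \sum k_i \geq k$.

To state the results, set $b_i = 3r_i - a_i$ and $h_i = k_i - d_i + r_i(g-1)$, and define
\[\ell_2 = r_2(2g-2) - d_2 - 3(h_2 - r_2), \quad \ell_3 = d_3 - 2k_3 - \tfrac{r_3}{2}(g-4), \quad \ell_4 = d_4 - 3(k_4 - r_4).\]
From now on, a \textit{type} is any collection of integers $(r_i,d_i,k_i)$ such that $r_i \geq 0$, $r_3$ is even, $d_i = k_i = 0$ whenever $r_i = 0$, and
\[h_1 = k_5 = 0, \qquad \ell_2, \ell_3, \ell_4 \geq 0.\]
Its rank, degree and slope are $r = \sum r_i$, $d = \sum d_i$ and $\mu = d/r$. The \textit{dual type} $\gamma^\vee$ has $(r_i,\ r_i(2g-2) - d_i,\ h_i)$ in position $6-i$. We write $d_{\leq j}$ for $\sum_{i \leq j} d_i$, and similarly for other partial sums.

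Write an integer $w$ as a sum of $r_4$ integers that differ by at most one, and let $\langle w \rangle_\rho$ be the sum of the $\rho$ largest. Put
\[\delta(\rho) := \max\{3\langle k_4 - r_4 \rangle_\rho,\ 3\langle k_4 - r_4 + \ell_4 \rangle_\rho - 2\ell_4\}.\]
We say $\gamma$ is \textit{stable} if each of $\gamma$ and $\gamma^\vee$ satisfies the following.
\begin{enumerate}
\item[(S1)] $d_{\leq j} < \mu\, r_{\leq j}$ whenever $0 < r_{\leq j} < r$.
\item[(S2)] $d_{\leq 3} + \delta(\rho) < \mu\,(r_{\leq 3} + \rho)$ whenever $0 < \rho < r_4$.
\item[(S3)] If $r = r_4 = \ell_4 \geq 2$, then $r$ does not divide $k_4$.
\end{enumerate}
Let $\nu_n(x,y) := \max\{0, y - e_1x\} + \max\{0, y - e_2x\}$. We say $\gamma$ is \textit{$n$-admissible} if
\begin{enumerate}
\item[(A1)] $k_{\geq j} \geq a_{\geq j}$ and $h_{\leq j} \geq 0$ for all $j$;
\item[(A2)] $k_{\geq 3} - a_{\geq 3} \geq \nu_n(r_2, h_2 + r_2)$ and $h_{\leq 3} \geq \nu_n(r_4, k_4)$.
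\end{enumerate}

\begin{theorem} \label{maint}
Let $f: C \to \pp^1$ be any trigonal curve, with genus $g$ and Maroni invariant $n$. Let $\gamma$ be a type of rank $r$, and assume
\begin{equation} \label{genus}
g \geq 3\lfloor r^2/4 \rfloor + 2.
\end{equation}
\begin{enumerate}
\item $\Sigma_\gamma(C,f)$ is non-empty if and only if $\gamma$ is stable and $n$-admissible.
\item When $\Sigma_\gamma(C,f)$ is non-empty, it is irreducible of dimension
\[D(\gamma) := 1 + \sum_{i \leq j} \big( r_ir_j(g-1) + r_id_j - r_jd_i + a_jb_i - a_jh_i - b_ik_j \big).\]
\end{enumerate}
Part (2) and the ``only if'' direction of (1) hold without \eqref{genus}.
\end{theorem}

For $r=1$, the special line bundles with sections have $r_4 = 1$ or $r_2 = 1$, and we recover the two families of components in \cite[Lemma 2.1]{L2}. Although the set of non-empty strata depends on $n$, the dimensions of the Brill--Noether loci do not.

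\begin{Corollary} \label{cordim}
Assume \eqref{genus} and let $k \geq 0$. On every trigonal curve of genus $g$, the locus $B(r,d,k)$ is non-empty if and only if there is a stable type $\gamma$ of rank $r$ and degree $d$ with $k(\gamma) \geq k$. There are finitely many such types. If $n_0 \in \{0,1\}$ has the parity of $g$, then $\dim B(r,d,k)$ is the maximum of $D(\gamma)$ over those that are $n_0$-admissible.
\end{Corollary}

The non-emptiness criterion has a closed form when the slope is not too near $g-1$. Serre duality gives the corresponding statement for slopes above $g-1$.

\begin{Corollary} \label{corne}
Assume \eqref{genus}, $r \geq 2$ and $0 < d/r \leq g+2-3r$. Write $d = 3sr + e$ with $1 \leq e \leq 3r$, and put
\[\epsilon = \begin{cases} \lceil \frac{r-e}{2} \rceil & \text{if $e < r$} \\ 1 & \text{if $e = r$} \\ 0 & \text{if $e > r$.} \end{cases}\]
On every trigonal curve of genus $g$, the locus $B(r,d,k)$ is non-empty if and only if
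\[k \leq (s+1)r - \min\{s+1, \epsilon\}.\]
\end{Corollary}

\begin{Example}[$g = 3t$, $r = 2$, $d = 2g-2$] \label{ex}
Let $t \geq 2$ and let $C$ be a general trigonal curve of genus $3t$. Consider the type whose non-zero entries are
\[(r_2,d_2,k_2) = (1,\ 3t-2,\ t), \qquad (r_4,d_4,k_4) = (1,\ 3t,\ t+1).\]
It is stable and $n_0$-admissible, with $D(\gamma) = t-1$. The stratum consists of extensions
\[0 \to \omega_C \otimes H^{-t} \to E \to H^{t} \to 0\]
with $h^0(E) = h^1(E) = 2t+1$. Both $F$ and $f_*E/F$ have rank $3$, so the expected codimension of the splitting type of $f_*E$ is
\[h^1(\sEnd(f_*E)) \geq 6(2t+1) - 9 = 4g-3.\]
The moduli space has dimension $4g-3$, yet we have found a family of dimension $t-1$. So the dimension theorem of \cite{L1} does not extend to stable bundles of rank two.
\end{Example}

\begin{warning}
Some bound on the rank is needed. By \cite{BGN}, $B(g+2,1,g+1)$ is empty, although the type with $(r_4,d_4,k_4) = (g+1,0,g+1)$ and $(r_5,d_5,k_5) = (1,1,0)$ is stable. When \eqref{genus} fails, we obtain only necessary conditions for non-emptiness and an upper bound for the dimension. Also, every component of $B(r,d,k)$ is the closure of a stratum, but we do not determine the containments among these closures.
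\end{warning}

The proof borrows several ideas. The classification over the function field is due to Dlab and Ringel \cite{DR}. Stratifying a stack of diagrams of bundles by generic type is a technique used for holomorphic chains in \cite{GHS}. For stability, we study subobjects that deform along with a general object, as Schofield \cite{Sch} does for quivers. Landesman and Litt \cite{LL} control such subbundles by a Clifford-type bound; Lemma \ref{free} plays that role here.

\section{Descriptions of the strata}

Let $\kk \subset \LL$ be the function fields of $\pp^1$ and $C$. A \textit{linear pair} $P = (U,V)$ is a finite-dimensional $\LL$-vector space $V$ together with a $\kk$-subspace $U$. A morphism $P \to P'$ is an $\LL$-linear map $V \to V'$ carrying $U$ into $U'$. We set
\[\Ext(P,P') := \coker\big(\Hom_\LL(V,V') \to \Hom_\kk(U, V'/U')\big).\]
The dual of $P$ is $P^\vee := (\{\lambda \in V^\vee : \Tr_{\LL/\kk} \lambda(U) = 0\},\ V^\vee)$.

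\begin{Lemma} \label{G2}
There are exactly five indecomposable linear pairs $P_i = (U_i,V_i)$, namely
\[P_1 = (\LL,\LL), \quad P_2 = (\ker \Tr, \LL), \quad P_3, \quad P_4 = (\kk,\LL), \quad P_5 = (0,\LL),\]
where $\dim_\kk U_3 = 3$ and $\dim_\LL V_3 = 2$. We have $P_i^\vee \cong P_{6-i}$ and
\begin{gather*}
\Hom(P_i,P_j) = 0 \text{ for } i<j, \qquad \Ext(P_j,P_i) = 0 \text{ for } i \leq j, \\
\Ext(P_i,P_j) \neq 0 \text{ for } j \geq i+2.
\end{gather*}
\end{Lemma}
\begin{proof}
The $\kk$-linear maps $U \to V$ are the representations of a species of type $G_2$. By \cite{DR}, dimension vectors give a bijection between its indecomposables and the six positive roots. All of them are preprojective, so $\Hom(P,P')$ and $\Ext(P,P')$ are never both non-zero for indecomposable $P$ and $P'$. The only indecomposable in which the map is not injective is $\kk \to 0$. The statements about $\Hom$ and $\Ext$ now follow from the sign of
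\[\dim_\kk \Hom(P,P') - \dim_\kk \Ext(P,P') = 3 \dim_\LL V \dim_\LL V' - \dim_\kk U \dim_\kk (V'/U').\]
The duals are identified by their dimension vectors.
\end{proof}

It follows that in any linear pair, the sum of the summands isomorphic to $P_1, \ldots, P_i$ does not depend on the decomposition. This defines the \textit{canonical filtration}, which all morphisms respect. We call a linear pair \textit{free} if $U \otimes_\kk \LL \to V$ is injective, that is, if it is a sum of copies of $P_4$ and $P_5$.

We will need a description of $(U,V) = P_3^{\oplus x}$. Since there are no non-zero morphisms to $P_5$, the map $U \otimes_\kk \LL \to V$ is onto. Its kernel $N$ has dimension $x$. Since there are no non-zero morphisms to $P_4$, the restriction map
\begin{equation} \label{P3}
\Hom_\kk(U,\kk) \to \Hom_\LL(N,\LL)
\end{equation}
is injective, and hence bijective. The pair is therefore recovered functorially from $N$. In particular, $\End(P_3) \cong \LL$, and this field acts transitively on $U_3 \smallsetminus \{0\}$.

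The morphisms between two linear pairs again form a linear pair
\[[P,P'] := (\Hom(P,P'),\ \Hom_\LL(V,V')).\]

\begin{Lemma} \label{homs}
\begin{enumerate}
\item If $i<j$, or if $i = j \in \{1,5\}$, then every morphism from $[P_j,P_i]$ to a free pair is zero.
\item Every morphism from $[P_3,P_3]$ to a free pair vanishes on $\End(P_3)$.
\item If $i<j$ and $0 \neq u \in U_j$, then $\Hom(P_j,P_i)\, u = U_i$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) If $i=1$ or $j=5$, then $[P_j,P_i]$ is a sum of copies of $P_1$. The remaining cases are covered by $[P_4,P_i] \cong P_i$ and $[P_j,P_2] \cong P_j^\vee$. Only $P_1$, $P_2$ and $P_3$ occur as summands, and these have no non-zero morphisms to free pairs.

(2) The $\LL$-span of $\End(P_3)$ is a commutative algebra of $2 \times 2$ matrices, so it has dimension at most $2$. Hence $[P_3,P_3]$ is not free, and the third step of its canonical filtration meets $\End(P_3)$ non-trivially. Composition with an element of $\End(P_3)$ preserves this step. The intersection is thus a non-zero ideal in the field $\End(P_3)$, so it is everything.

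(3) This is clear if $i=1$ or $j \geq 4$. For $(i,j) = (2,3)$, a non-zero morphism $P_3 \to P_2$ carries $U_3$ onto $U_2$, as otherwise it would give a non-zero morphism $P_3 \to P_4$. Now use the transitivity of $\End(P_3)$.
\end{proof}

We now return to the curve. A \textit{pair} $M = (F,E)$ is a vector bundle $E$ on $C$ together with an arbitrary coherent subsheaf $F \subset f_*E$. We write $Q = f_*E/F$, and $M_\kk$ for the generic fiber, which is a linear pair. The canonical filtration of $M_\kk$ extends to subbundles $E^i \subset E$. Put
\[F^i = F \cap f_*E^i, \qquad M^i = (F^i,E^i), \qquad M_i = M^i/M^{i-1} = (F_i,E_i).\]
This defines the type of $M$. The sheaf $Q_i = f_*E_i/F_i$ has rank $b_i$ and $\chi(Q_i) = -h_i$. If $Q$ is locally free, then $Q_1 = 0$, and duality for $f$ gives a \textit{dual pair}
\[M^\vee := (Q^\vee \otimes \omega_{\pp^1},\ E^\vee \otimes \omega_C).\]
If all the $Q_i$ are locally free, then the graded pieces of $M^\vee$ are the $M_i^\vee$ in reverse order, so $M^\vee$ has the dual type.

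Given two pairs, consider the complex on $\pp^1$
\[\sHom(F,F') \oplus f_*\sHom(E,E') \longrightarrow \sHom(F, f_*E')\]
in degrees $0$ and $1$. Write $\sHom(M,M')$ for its kernel and $\HH^p(M,M')$ for its hypercohomology. By the usual \v{C}ech computation (compare \cite{GK}), $\HH^0$ is the space of morphisms and $\HH^1$ classifies extensions. When $M = M'$, the space $\HH^1$ classifies first order deformations and $\HH^2$ contains the obstructions. The cokernel of the complex has generic fiber $\Ext(M_\kk, M'_\kk)$, so
\begin{equation} \label{H2}
\Ext(M_\kk, M'_\kk) = 0 \quad \Longrightarrow \quad \HH^2(M,M') = 0.
\end{equation}
The Euler characteristic is $\chi(M,M') = \chi(E,E') - \chi(F,Q')$. Riemann--Roch gives
\begin{equation} \label{euler}
-\chi(M_j,M_i) = r_ir_j(g-1) + r_id_j - r_jd_i + a_jb_i - a_jh_i - b_ik_j.
\end{equation}

Let $\X_i$ be the stack of pairs with invariants $(r_i,d_i,k_i)$ whose generic fiber is a sum of copies of $P_i$. We assume $h_1 = 0$ if $i=1$, $k_5 = 0$ if $i=5$, and $r_3$ even if $i=3$.

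\begin{Lemma} \label{pure}
The stack $\X_i$ is non-empty if and only if $i \in \{1,5\}$ or $\ell_i \geq 0$. It is then smooth and irreducible of dimension $-\chi(M_i,M_i)$, and its general member has $Q$ locally free.

The general member of $\X_3$ has $E = f^*F/G^\vee$, where $G$ is a general bundle of rank $r_3/2$ on $C$ and $F^\vee \subset f_*G$ is a general subsheaf of colength $\ell_3$.
\end{Lemma}
\begin{proof}
By Lemma \ref{G2}, a linear pair with $\Ext(P,P) = 0$ involves at most two of the $P_j$, with consecutive indices. If its dimension vector is a multiple of that of $P_i$, it must be a sum of copies of $P_i$. Thus $\X_i$ is open in the stack of all pairs. By \eqref{H2}, it is smooth of pure dimension $-\chi(M_i,M_i)$. For $i = 1,5$, it is the stack of vector bundles on $C$ of the given rank and degree.

Suppose $i \in \{2,3,4\}$. By \eqref{euler}, raising $k_i$ by $t$ lowers the dimension by $3r_it$. A subsheaf of colength $t$ in a bundle of rank $a_i$ depends on $a_it < 3r_it$ parameters. Hence the pairs in which $F$ is not saturated have positive codimension.

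A member of $\X_4$ is a bundle $F$ on $\pp^1$ together with an inclusion $f^*F \subset E$ of colength $\ell_4$. These exist if and only if $\ell_4 \geq 0$, and they form an irreducible family. The case $i=2$ follows by duality.

Finally, let $(F,E) \in \X_3$ and $x = r_3/2$. The kernel of $f^*F \to E$ is a subbundle $G^\vee$ of rank $x$. By \eqref{P3}, we have inclusions $F^\vee \subset f_*G$ and $f^*F/G^\vee \subset E$ of finite colengths
\[u = \deg G - x(g-1) - 6x + k_3, \qquad v = d_3 - 3(k_3 - 3x) - \deg G.\]
Thus $\ell_3 = u+v \geq 0$. Conversely, any $G$, any finite colength subsheaf $F^\vee \subset f_*G$ that generates $G$, and any bundle $E$ containing $f^*F/G^\vee$ with finite colength give a pair with generic fiber $P_3^{\oplus x}$. A general $F^\vee$ does generate $G$, since it is cut out by general hyperplanes at distinct non-branch points. So the locus with given $(u,v)$ is non-empty and irreducible of dimension
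\[x^2(g-1) + 3xu + 2xv = x^2(g-1) + 3x\ell_3 - xv.\]
As $\X_3$ has pure dimension, the locus $v=0$ is dense.
\end{proof}

In particular, the type of a vector bundle satisfies the numerical conditions imposed in the introduction. For a type $\gamma$, let $\X_\gamma$ be the stack of pairs with a filtration whose $i$th graded piece lies in $\X_i$.

\begin{Lemma} \label{stack}
For every type $\gamma$, the stack $\X_\gamma$ is non-empty, smooth and irreducible of dimension $D(\gamma) - 1$. Its points, with their automorphism groups, are exactly the pairs of type $\gamma$.
\end{Lemma}
\begin{proof}
We build $M^j$ as an extension of $M_j$ by $M^{j-1}$. By Lemma \ref{G2}, the extension splits at the generic point, so the given filtration is the canonical one. By \eqref{H2}, $\HH^2(M_j,M^{j-1}) = 0$. The extensions therefore form a vector bundle stack of rank $-\chi(M_j,M^{j-1})$. Now apply Lemma \ref{pure} and add up \eqref{euler}.
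\end{proof}

The proof shows that in a general member of $\X_\gamma$, all graded pieces and extension classes are general. Also, the dual of a general member of $\X_\gamma$ is a general member of $\X_{\gamma^\vee}$.

The stratum $\Sigma_\gamma(C,f)$ corresponds to the open substack of $\X_\gamma$ where
\begin{equation} \label{open}
H^1(F(-1)) = 0, \qquad H^0(Q) = 0, \qquad E \text{ is stable.}
\end{equation}
Indeed, the first two conditions say exactly that $F$ is the non-negative part of $f_*E$. It remains to decide when each condition holds for a general pair. We treat the first two in Proposition \ref{coh} and the third in Proposition \ref{stab}.

\section{Cohomology of general pairs}

A bundle on $\pp^1$ is \textit{balanced} if the degrees of its summands differ by at most one. General elementary modifications of a balanced bundle are balanced. The push forward of a general bundle on $C$ is also balanced, because a general bundle of any rank and degree has $h^0 = 0$ or $h^1 = 0$.

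\begin{prop} \label{coh}
Let $(F,E)$ be a general member of $\X_\gamma$ and let $t$ be an integer. Put $c_i = \chi(F_i(-t)) = k_i - ta_i$. Then $H^1(F(-t)) = 0$ if and only if
\[c_{\geq j} \geq 0 \text{ for all $j$}, \qquad \text{and} \qquad c_{\geq 3} \geq \nu_n(r_2, h_2 + tr_2).\]
\end{prop}
\begin{proof}
We begin with the graded pieces. By the descriptions in Lemma \ref{pure}, $F_j$ is balanced for $j \neq 2$, so $h^1(F_j(-t)) = \max\{0,-c_j\}$.

For $j=2$, write $M_2^\vee = (W,A)$. Then $W$ is balanced with $\chi(W) = h_2$, and $A \supset f^*W$ is a general modification of length $\ell_2$. The sections of $F_2(-t)$ are the sections of
\[Z := \big(W(t-e_1) \oplus W(t-e_2)\big)^\vee \otimes \omega_{\pp^1} \ \subset\ f_*(f^*W^\vee \otimes \omega_C)(-t)\]
that lie in a general hyperplane at each of $\ell_2$ general points of $C$. Each such condition lowers the dimension by one, unless no sections remain. Hence $h^0(F_2(-t)) = \max\{0, h^0(Z) - \ell_2\}$. Since $c_2 = \chi(Z) - \ell_2$, we obtain
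\[h^1(F_2(-t)) = \max\{-c_2,\ h^1(Z)\} = \max\{-c_2,\ \nu_n(r_2, h_2 + tr_2)\}.\]

Next, we claim that each connecting map
\[\partial: H^0(F_j(-t)) \to H^1(F^{j-1}(-t))\]
is injective or surjective. This map depends linearly on the extension class in $\HH^1(M_j,M^{j-1})$. Our class is general, so $\partial$ has the largest rank in this linear family. Every member of the family therefore sends $\ker \partial$ into the image of $\partial$.

Suppose $0 \neq u \in \ker \partial$, and suppose $0 \neq \lambda \in \Hom(F^{j-1}(-t), \omega_{\pp^1})$ annihilates the image of $\partial$. Using the classes in $H^1(\sHom(M_j,M^{j-1})) \subset \HH^1(M_j,M^{j-1})$, we see that the map
\[\sHom(M_j,M^{j-1}) \to \omega_{\pp^1}, \qquad \theta \mapsto \lambda(\theta u)\]
is zero on $H^1$. By Serre duality, it is the zero map. This contradicts Lemma \ref{homs}~(3), proving the claim.

The claim gives
\[h^1(F^j(-t)) = \max\{h^1(F_j(-t)),\ h^1(F^{j-1}(-t)) - c_j\}.\]
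By induction, $H^1(F(-t)) = 0$ if and only if $h^1(F_j(-t)) \leq c_{\geq j+1}$ for all $j$. Substituting the values found above finishes the proof.
\end{proof}

\section{Stability of general pairs}

The hypothesis on the genus enters only through the following lemma. Its last step is a form of Maroni's bound for line bundles (see \cite{MS}).

\begin{Lemma} \label{free}
Let $A$ be a vector bundle of rank $R$ on $C$ with $\mu_{\max}(A) \leq 0$. Let $B \subset f_*A$ be the sum of the summands of degree at least $-1$. If $g \geq 3R+2$, then the generic fiber of $(B,A)$ is free.
\end{Lemma}
\begin{proof}
Since $B(1)$ is globally generated, there is a subspace $S \subset H^0(B(1)) = H^0(A \otimes H)$ such that $S \otimes \kk$ maps isomorphically to the generic fiber of $B(1)$. We must show that $S \otimes \O_C \to A \otimes H$ is injective.

If not, choose a minimal subspace $S' \subset S$ on which injectivity fails, and let its dimension be $m+1$. By minimality, the image of $S' \otimes \O_C$ has rank $m \leq R$, the kernel is a line bundle $L^{-1}$, and $S'^\vee \to H^0(L)$ is injective. The image has the same degree as $L$, so
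\[h^0(L) \geq m+1, \qquad \deg L \leq 3m.\]
The generic fiber of the kernel contains no non-zero vector of $S' \otimes \kk$. So two sections of $L$ have a ratio outside $\kk$, and $f_*L$ has at most one negative summand.

Let $h = h^1(L)$. Riemann--Roch gives $h \geq m + g - \deg L$. If $h = 0$, then $g \leq 2m$. Otherwise, the negative summand of $f_*L$ is $\O_{\pp^1}(-h-1)$, so $\omega_C \otimes L^{-1} \otimes H^{1-h}$ has a section. Thus
\[2g - 2 - \deg L \geq 3(h-1) \geq 3(m + g - \deg L - 1),\]
which gives $g \leq 2\deg L - 3m + 1 \leq 3m+1$. Both cases contradict $g \geq 3R+2$.
\end{proof}

Let $M = (F,E)$ be a member of $\X_\gamma$. We call a subbundle $0 \neq E' \subsetneq E$ \textit{persistent} if
\begin{enumerate}
\item[(i)] $E'$ is a step of the Harder--Narasimhan filtration, or $E$ is semistable and $\mu(E') = \mu(E)$; and
\item[(ii)] $E'$ extends along every first order deformation of $M$ in $\X_\gamma$.
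\end{enumerate}
Suppose $M$ is general. Generic smoothness, applied to relative Quot schemes over a smooth atlas of $\X_\gamma$, shows that every proper non-zero step of the Harder--Narasimhan filtration is persistent. It also shows that a persistent subbundle exists if $E$ is strictly semistable.

Given a persistent $E'$, put $E'' = E/E'$ and $A = \sHom(E',E'')$, and define $B \subset f_*A$ as in Lemma \ref{free}. Let $V'$, $V$, $V''$ be the generic fibers of $E'$, $E$, $E''$.

\begin{Lemma} \label{key}
Assume \eqref{genus} and let $E'$ be persistent. Then $(B_\kk, \Hom_\LL(V',V''))$ is free, and the natural map $\End_\LL(V) \to \Hom_\LL(V',V'')$ sends $\End(M_\kk)$ into $B_\kk$.
\end{Lemma}
\begin{proof}
In characteristic zero, $\mu_{\max}(A) = \mu_{\max}(E'') - \mu_{\min}(E') \leq 0$. Also $\rk A \leq \lfloor r^2/4 \rfloor$, so Lemma \ref{free} gives the first statement.

Local endomorphisms of $M$ preserve the canonical filtration. Every class in $H^1(\sHom(M,M))$ therefore defines a first order deformation of $M$ in $\X_\gamma$. The obstruction to extending $E'$ is the image of this class in $H^1(f_*A)$. Hence $\sHom(M,M) \to f_*A$ is zero on $H^1$. By Serre duality, its composition with any map $f_*A \to \omega_{\pp^1}$ is zero. The common kernel of all these maps is $B$.
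\end{proof}

We first apply this to a single graded piece.

\begin{Lemma} \label{four}
Let $M = (W,E)$ be a general member of $\X_4$, and write $m = r_4$ and $\ell = \ell_4$.
\begin{enumerate}
\item For $0 \leq \rho \leq m$, the bundle $E$ has a subbundle of rank $\rho$ and degree at least $\delta(\rho)$.
\item If $\ell = m$ and $m \mid k_4$, then $E$ is a sum of line bundles of equal degree.
\item Otherwise, if $g \geq 3\lfloor m^2/4 \rfloor + 2$, every persistent $E' \subset E$ has $\deg E' \leq \delta(\rk E')$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The bundle $W$ is balanced of degree $w = k_4 - m$. There are general points $p_1, \ldots, p_\ell \in C$, with images $y_i \in \pp^1$, and general lines $\Lambda_i \subset W|_{y_i}$, such that $E$ is obtained from $f^*W$ by allowing a simple pole at $p_i$ in the direction $\Lambda_i$. Let $W^+$ be obtained from $W$ by allowing a simple pole at each $y_i$ in the direction $\Lambda_i$. Then $W^+$ is balanced of degree $w + \ell$, and
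\[f^*W \subset E \subset f^*W^+\]
with colengths $\ell$ and $2\ell$.

The largest degrees of rank $\rho$ subbundles of $W$ and $W^+$ are $\langle w \rangle_\rho$ and $\langle w + \ell \rangle_\rho$. Pulling these subbundles back and intersecting with $E$ proves (1). In case (2), $W = \O_{\pp^1}(c)^{\oplus m}$ for some $c$ and the $\Lambda_i$ give a basis, so $E = \bigoplus H^c(p_i)$.

For (3), let $E'$ and $E''$ have ranks $m'$ and $m''$. We first show that $V'$ is defined over $\kk$. By Lemma \ref{key}, $\dim_\kk B_\kk \leq m'm''$, so the kernel of $\End_\kk(W_\kk) \to \Hom_\LL(V',V'')$ has dimension at least $m^2 - m'm''$. Its $\LL$-span is therefore the whole algebra of endomorphisms of $V = W_\kk \otimes_\kk \LL$ that preserve $V'$. Over any field extension, $V'$ is the only proper non-zero subspace invariant under this algebra. By Galois descent, $V' = W'_\kk \otimes_\kk \LL$ for a subbundle $W' \subset W$.

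Put $W'' = W/W'$. Suppose $\ell'$ of the lines $\Lambda_i$ lie in $W'$, and let $\ell'' = \ell - \ell'$. Then $E'$ is the modification of $f^*W'$ along these $\ell'$ lines, and $E''$ is the modification of $f^*W''$ along the images of the others. Let $W'^+ \subset W^+$ be the modification of $W'$ along the same $\ell'$ lines. We have
\[\deg E' = 3\deg W' + \ell' = 3\deg W'^+ - 2\ell'.\]
If $\ell' = 0$, the first expression shows $\deg E' \leq \delta(m')$. If $\ell'' = 0$, the second does. We finish by showing that $\ell', \ell'' > 0$ forces case (2).

The space $B_\kk$ contains $\Hom_\kk(W'_\kk, W''_\kk)$ by Lemma \ref{key}, so the two are equal. Thus $B$ is the sheaf of rational maps $W' \dashrightarrow W''$ whose pull back sends $E'$ into $E''$. Such a map is regular, since every fiber of $f$ contains a point other than the $p_i$. The only further condition is that it kills each $\Lambda_i$ lying in $W'$. Hence $B = \sHom(W'^+,W'')$. The summands of $B$ have degree at least $-1$, so there is an integer $c$ such that all summands of $W''$ have degree at least $c$, and all summands of $W'^+$ have degree at most $c+1$.

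Choose $\Lambda_i \not\subset W'$, and a section of $W''(-c)$ whose value at $y_i$ spans the image of $\Lambda_i$. It gives a non-zero map $H^c(p_i) \to E''$, so $\mu_{\max}(E'') \geq 3c+1$.

Next choose $\Lambda_j \subset W'$, and a non-zero map $W'^+ \to \O_{\pp^1}(c+1)$ whose restriction to $W'$ vanishes at $y_j$. The induced map $E' \to H^{c+1}$ vanishes at the two points of $f^{-1}(y_j)$ other than $p_j$. It thus lands in $H^c(p_j)$, so $\mu_{\min}(E') \leq 3c+1$.

These inequalities show that $E'$ is not a step of the Harder--Narasimhan filtration. So $E$, $E'$ and $E''$ are semistable of slope $3c+1$. This forces $W'' = \O_{\pp^1}(c)^{\oplus m''}$ and $W'^+ = \O_{\pp^1}(c+1)^{\oplus m'}$. Comparing degrees gives $\ell'' = m''$ and $\ell' = m'$. Therefore $\ell = m$ and $w = cm$, which is case (2).
\end{proof}

\begin{Lemma} \label{between}
Assume \eqref{genus}. Let $M = (F,E)$ be a general member of $\X_\gamma$ and let $E'$ be persistent. Then either $E' = E^i$ for some $i$, or $E^{i-1} \subsetneq E' \subsetneq E^i$ with $i \in \{2,4\}$.
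\end{Lemma}
\begin{proof}
Decompose $M_\kk$ into indecomposables. By Lemma \ref{key}, the map $\End_\LL(V) \to \Hom_\LL(V',V'')$ is a morphism from $[M_\kk,M_\kk]$ to a free pair. Its kernel consists of the endomorphisms that preserve $V'$. By Lemma \ref{homs} (1), $V'$ is preserved by every $\LL$-linear map from a summand $P_j$ to a summand $P_i$ with $i<j$. Taking the least $i$ with $E' \subset E^i$, we conclude that $E^{i-1} \subsetneq E' \subset E^i$.

Put $S = E'/E^{i-1}$. If $i \in \{1,5\}$, the same lemma shows that the generic fiber of $S$ is invariant under all $\LL$-linear endomorphisms of that of $E_i$. So $S = E_i$.

Suppose $i = 3$, and put $x = r_3/2$. By Lemma \ref{homs} (2), the generic fiber of $S$ is invariant under $\End(P_3^{\oplus x})$. Write $\LL \otimes_\kk \LL = \LL \times \DD$, where $\DD$ is a quadratic \'etale $\LL$-algebra. By \eqref{P3}, the generic fiber of $E_3$ is $\DD^x$, and the $\LL$-span of $\End(P_3^{\oplus x})$ is the algebra of $x \times x$ matrices over $\DD$. The invariant subspaces therefore correspond to the ideals of $\DD$. If $f$ is not Galois, then $\DD$ is a field and $S = E_3$.

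If $f$ is Galois, with generator $\sigma$, there are exactly two proper non-zero invariant subbundles $S_+, S_- \subset E_3$. Write $E_3 = f^*F_3/G^\vee$ as in Lemma \ref{pure}. Then $S_\pm = T_\pm/G^\vee$, where $T_\pm$ is the saturation of $G^\vee + \sigma^{\pm 1}G^\vee$ in $f^*F_3$. Since $\sigma T_- = T_+$, the bundles $S_+$ and $S_-$ have the same degree. At a ramification point, $\sigma$ acts trivially on the fiber of $f^*F_3$, so $S_+$ and $S_-$ have the same fiber there. The injection $S_+ \oplus S_- \to E_3$ is thus not onto, and $\mu(S_\pm) < \mu(E_3)$. On the other hand, if $S \neq E_3$, then
\[\mu(S) \geq \mu_{\min}(E') \geq \mu_{\max}(E'') \geq \mu(E_3/S).\]
So again $S = E_3$.
\end{proof}

\begin{prop} \label{stab}
Let $(F,E)$ be a general member of $\X_\gamma$. If $E$ is stable, then $\gamma$ is stable. The converse holds under \eqref{genus}.
\end{prop}
\begin{proof}
Suppose $E$ is stable. The subbundles $E^j$ give (S1). The preimages in $E^4$ of the subbundles in Lemma \ref{four} (1) give (S2), and Lemma \ref{four} (2) gives (S3). The same applies to the dual pair.

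Conversely, suppose that $\gamma$ is stable and $E$ is not. Choose a persistent $E'$; it has $\mu(E') \geq \mu$. By (S1) and Lemma \ref{between}, $E^{i-1} \subsetneq E' \subsetneq E^i$ with $i \in \{2,4\}$. Replacing $M$ by $M^\vee$ and $E'$ by its annihilator if necessary, we may assume $i=4$. For a subbundle $S \subset E_4$, put
\[\varphi(S) = d_{\leq 3} + \deg S - \mu\,(r_{\leq 3} + \rk S).\]
Then $\varphi(E'/E^3) \geq 0$. By Lemma \ref{four} and (S2), $\varphi$ is negative on every proper non-zero step of the Harder--Narasimhan filtration of $E_4$. By (S1), $\varphi(0) \leq 0$ and $\varphi(E_4) \leq 0$, with equality only if $E^3 = 0$ and $E^4 = E$, respectively.

The rank and degree of $E'/E^3$ give a point on or below the Harder--Narasimhan polygon of $E_4$, and $0 < \rk (E'/E^3) < r_4$. So we must have $E = E_4$, and this bundle must be semistable. Now (S3) lets us apply Lemma \ref{four} (3) to $E'$ itself. It gives $\mu \rk E' = \deg E' \leq \delta(\rk E')$, contradicting (S2).
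\end{proof}

\section{Proof of Theorem and Corollaries}

\begin{proof}[Proof of Theorem \ref{maint}]
Since $\X_\gamma$ is irreducible, $\Sigma_\gamma(C,f)$ is non-empty if and only if each condition in \eqref{open} holds for a general pair. Proposition \ref{coh} with $t=1$ shows that $H^1(F(-1)) = 0$ is equivalent to the first inequalities in (A1) and (A2). By Serre duality, $H^0(Q) = 0$ if and only if $H^1(Q^\vee \otimes \omega_{\pp^1}) = 0$. Proposition \ref{coh} for $\gamma^\vee$ with $t=0$ shows that this is equivalent to the second inequalities in (A1) and (A2). Together with Proposition \ref{stab}, this proves (1).

On the open substack \eqref{open}, the subsheaf $F$ is determined by $E$, and the automorphism groups are $\mathbb{G}_m$. By Lemma \ref{stack}, if this substack is non-empty, its image $\Sigma_\gamma(C,f)$ in the moduli space is irreducible of dimension $D(\gamma)$. We used \eqref{genus} only for the converse in Proposition \ref{stab}.
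\end{proof}

Both corollaries use an upper bound for $k(\gamma)$. Put $\chi_i = d_i - r_i(g-1)$. The conditions $h_1 = 0$ and $\ell_2,\ell_3,\ell_4 \geq 0$ can be written as
\begin{equation} \label{ki}
\begin{aligned}
3k_1 &= d_1 + 3r_1 + 2\chi_1 - r_1(g+2), & \qquad 3k_2 &\leq d_2 + 3r_2 + \chi_2, \\
3k_3 &\leq d_3 + 3r_3 + \tfrac12\chi_3 - \tfrac14 r_3(g+2), & 3k_4 &\leq d_4 + 3r_4.
\end{aligned}
\end{equation}
Adding these gives
\begin{equation} \label{bound}
3k(\gamma) \leq d_{\leq 4} + 3r + \chi_{\leq 1} + \tfrac12\chi_{\leq 2} + \tfrac12\chi_{\leq 3},
\end{equation}
with strict inequality if $r_1 + r_3 > 0$.

\begin{proof}[Proof of Corollary \ref{cordim}]
By (S1), each $d_{\leq j}$ is bounded above. If $k(\gamma) \geq 0$, then \eqref{bound} bounds each of them below, and \eqref{ki} then bounds the $k_i$. This proves finiteness.

If $\gamma$ is stable and $(F,E) \in \X_\gamma$ is general, then $E$ is stable and $h^0(E) \geq \chi(F) = k(\gamma)$. Conversely, every stable bundle has a stable type $\gamma$ with $h^0(E) = k(\gamma)$. This proves the criterion for non-emptiness.

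Since $e_1 + e_2 = g+2$, convexity gives $\nu_n \geq \nu_{n_0}$. Thus $n$-admissible types are $n_0$-admissible, and Theorem \ref{maint} shows that $\dim B(r,d,k)$ is at most the stated maximum.

For the reverse inequality, let $\gamma$ be stable and $n_0$-admissible with $k(\gamma) \geq k$. Trigonal curves of genus $g$ form an irreducible family whose general member has Maroni invariant $n_0$ (see \cite{MS}). So $f$ is a fiber of a family of triple covers over a smooth connected curve $T$, whose general fiber has Maroni invariant $n_0$. The construction of $\X_\gamma$ works over $T$, and the vanishing of the obstruction spaces \eqref{H2} shows that the resulting stack is smooth over $T$. Its fibers are irreducible, so it is irreducible.

Let $Y$ be the closure of the image of its stable locus in the relative moduli space of stable bundles. Every bundle in $Y$ has at least $k$ sections. By Theorem \ref{maint}, the general fiber of $Y \to T$ has dimension at least $D(\gamma)$. By Proposition \ref{stab}, the fiber over $f$ is non-empty. As $Y$ is irreducible, that fiber also has dimension at least $D(\gamma)$.
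\end{proof}

\begin{proof}[Proof of Corollary \ref{corne}]
Let $\kappa = (s+1)r - \min\{s+1,\epsilon\}$. We must show that $\kappa$ is the largest value of $k(\gamma)$ among stable types. Note that $3s < \mu \leq 3s+3$.

First consider stable types with $r_1 = r_2 = r_3 = 0$ and $r_4 > 0$, and put $w = k_4 - r_4$. We have $3\lceil w/r_4 \rceil < \mu$. This follows from (S2) with $\rho = 1$ if $r_4 \geq 2$, and from (S1) if $r_4 = 1$. Hence $k_4 \leq (s+1)r_4$. Among types with $r_5 > 0$, the largest value of $k(\gamma)$ is therefore $(s+1)(r-1)$. It is attained by $r_4 = r-1$, $w = sr_4$ and $\ell_4 = 0$.

If $r_4 = r$, write $w = sr - j$, so that $\ell_4 = e + 3j$. Since $\langle \, \cdot \, \rangle_\rho$ is concave in $\rho$, condition (S2) is equivalent to
\[3\lceil w/r \rceil < \mu < 3\lfloor (w + \ell_4)/r \rfloor.\]
This says that $j \geq 0$ and $e + 2j \geq r$. Condition (S3) then excludes only the case $j = 0$, $e = r$. The least allowed $j$ is $\epsilon$, which gives $k(\gamma) = (s+1)r - \epsilon$. So the largest value among types with $r_1 = r_2 = r_3 = 0$ is $\kappa$. Since $e + 3\epsilon \leq 3r$, we also have $3\kappa \geq d$.

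Now suppose $\gamma$ is stable and $r_1 + r_2 + r_3 > 0$. Put $\tau = g - 1 - \mu \geq 3r-3$. By (S1), $d_{\leq 4} \leq d$ and $\chi_{\leq j} \leq -\tau\, r_{\leq j}$. Then \eqref{bound} gives
\[3k(\gamma) \leq d + 3r - \tau\,(2r_1 + r_2 + \tfrac12 r_3) \leq d + 3r - \tau.\]
The first inequality is strict if $r_1 + r_3 > 0$, or if $r_{\leq 2} = 1$. The second is strict if $r_2 \geq 2$. In every case, $3k(\gamma) < d + 3 \leq 3\kappa + 3$, so $k(\gamma) \leq \kappa$.
\end{proof}

\end{document}
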